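# Convergence Rates for Regression with a Degenerate Design in Several Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study regression on $\mathbb R^d$ with a random design that may vanish, explode, concentrate on singular sets or have heavy tails. The regression function has Hölder smoothness of any order. It, or one of its derivatives, is estimated at a point, uniformly, or in the $L^p$ norm of a target law. We prove that if the design and the target are generated by subanalytic maps, then the minimax risk of this particular pair is $n^{-a}$ up to powers of $\log n$. The exponent $a$ is given by finitely many rational functions of the parameters. It is attained by an estimator that does not know the design, and an algorithm computes it in the semialgebraic case. The proof combines Fefferman's finiteness principle with analytic parametrization.

*Key words:* covariate shift, degenerate design, minimax, subanalytic geometry, Whitney extension.

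*2020 Mathematics Subject Classification:* 62G08, 62C20, 32B20.

## 1. Introduction

**1.1. The model.** The data are $n$ independent pairs $(X_i,Y_i)\in\mathbb R^d\times\mathbb R$ with
$$Y_i=f(X_i)+\xi_i.\tag{1.1}$$
The $X_i$ have law $\mu$, called the design. The errors are $N(0,\sigma^2)$ and independent of the $X_i$, with $\sigma>0$ fixed.

Write the smoothness as $s=m+\alpha$, with $m$ an integer and $0<\alpha\le1$. The space $C^s(\mathbb R^d)$ has the norm
$$\|f\|=\max\Big\{\max_{|l|\le m}\sup|\partial^lf|,\ \max_{|l|=m}\sup_{x\ne y}\frac{|\partial^lf(x)-\partial^lf(y)|}{|x-y|^\alpha}\Big\},$$
and $\Sigma$ is its unit ball. Fix a multi-index $\nu$ with $|\nu|\le m$, a target law $Q$ and $p\in[1,\infty]$. The minimax risk is
$$\mathcal R_n=\inf_T\sup_{f\in\Sigma}\big(\mathbb E\|T-\partial^\nu f\|_{L^p(Q)}^p\big)^{1/p},\tag{1.2}$$
where the exponents $p$ and $1/p$ are dropped if $p=\infty$. A Dirac mass $Q$ gives pointwise estimation, and $Q\neq\mu$ gives covariate shift.

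**1.2. Motivations.** Following Hall *et al.* (1997), Gaïffas (2005) treated a univariate design density that is regularly varying with index $\beta$ at $x_0$. He proved that the minimax rate at $x_0$ is $n^{-s/(1+2s+\beta)}$ times a slowly varying factor. Integrated risks were studied by Antoniadis *et al.* (2014), and covariate shift by Schmidt-Hieber and Zamolodtchikov (2024) and Zhou and Yang (2025). In these works, a design that behaves like a power leads to a rate that is essentially a power of $n$. The exponent is a piecewise rational function of the parameters. We ask whether this is a general law.

In several dimensions, the general results that we know concern $s\le1$. See Kpotufe and Martinet (2021) for classification, and Pathak *et al.* (2022) and Zamolodtchikov (2026) for regression. Their lower bounds hold for the worst pair $(\mu,Q)$ in a class. For $s>1$, Bickel and Li (2007) treat smooth manifolds. Bertin and Klutchnikoff (2026) obtain the rate of density estimation at a fixed point under a volume condition and a Bernstein–Markov condition, and on two special domains.

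There is a reason for the barrier at $s=1$. When $s\le1$, the hardest perturbation at $x$ is a radial bump, so only the masses of balls matter. A smoother function can be large at $x$ and still almost vanish on the design, by bending along with it. The rate then depends on curvature, tangency and thickness at all scales. For $s>1$ and a general semialgebraic pair $(\mu,Q)$, we know of no earlier proof that $\log\mathcal R_n/\log n$ even converges.

We show that the law holds for all subanalytic pairs, in every dimension and for every $s$, $\nu$ and $p$.

**1.3. Organization of the paper.** Section 2 states the three theorems and gives an example. Section 3 reduces the risk to a modulus of continuity and constructs the estimator. Section 4 contains the central step, which replaces the modulus by a finite-dimensional quantity. Section 5 discusses the results, and Section 6 contains the proofs. The facts that we quote from geometry are collected in the Appendix.

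## 2. Main Results

**2.1. Tame designs.** "Subanalytic" always means globally subanalytic. This class of sets and maps contains the semialgebraic ones and the restrictions of analytic functions to compact cubes. It is stable under composition, Boolean operations and projection. Subanalytic maps may be unbounded or discontinuous.

To let the design depend on $n$, fix $r\ge0$ and $\tau\in(0,\infty)^r$, and put $t_n=(n^{-\tau_1},\dots,n^{-\tau_r})$.

**Definition 1.** A sequence of laws $\mu_n$ is *tame* if $\mu_n$ is the law of $G(t_n,U)$, where

- $G:(0,1)^r\times(0,1)^D\to\mathbb R^d$ is subanalytic;
- $U$ has a density proportional to $g(u)\prod_{i=1}^Du_i^{\beta_i-1}$ on $(0,1)^D$, with $\beta\in(0,\infty)^D$ and $g$ subanalytic, bounded and bounded away from $0$.

**Remark.** The definition covers Beta, Dirichlet and Pareto laws with real parameters, Dirac masses, and outputs of ReLU networks with uniform input. It also covers products and mixtures of such laws, in any combination of dimensions. By rectilinearization (Bierstone and Milman (1988), Parusiński (1994)), it covers subanalytic densities with respect to Hausdorff measure on subanalytic sets. The parameter $t_n$ allows moving estimation points, shrinking tubes, and pooled samples containing a fraction $n^{-\tau}$ of target data.

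**2.2. The minimax exponent.** Let $\mu=\mu_n$ and $Q=Q_n$ be tame, with data $(G,g,\beta)$ and $(G',g',\beta')$. If $p=\infty$, assume that $G'$ is bounded. Put $\theta=(s,1/p,\beta,\beta',\tau)$.

**Theorem 1.** *There are $a(\theta)\in[0,1/2]$ and $C>0$ such that, for large $n$,*
$$n^{-a(\theta)}(\log n)^{-C}\le\mathcal R_n\le n^{-a(\theta)}(\log n)^{C}.\tag{2.1}$$
*Moreover, given $G,G',\nu$ and $m$, there is a finite list of rational functions with rational coefficients such that, for every $\theta$ with $m<s\le m+1$, the number $a(\theta)$ is the value at $\theta$ of one of them. Along any segment of parameters, finitely many intervals suffice for a single formula to hold on each. In particular, $a(\theta)$ is rational when $\theta$ is.*

In (1.2) the estimator may use $\mu$. This knowledge does not affect the exponent.

**Theorem 2.** *There is an estimator, depending only on $n,d,s$ and $\nu$, whose maximal risk over $\Sigma$ satisfies the upper bound in (2.1), possibly with a larger $C$, for every tame design, every tame target and every $p$ as above.*

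**Theorem 3.** *For each $d$ and $m$ there is an algorithm with the following specification. Its input consists of semialgebraic maps $G,G'$ defined over $\mathbb Q$, the index $\nu$, and a rational $\theta$. Its output is $a(\theta)$.*

**Example.** Let $d=2$ and $1<s\le2$, and let $1<\gamma\le\gamma'$ be rational. Take
$$X=(U_1,\ U_1^\gamma+U_1^{\gamma'}U_2),$$
where $U_1$ has density $\beta u^{\beta-1}$ and $U_2$ is uniform and independent of $U_1$. This design fills a curved horn. The exponent for $\partial_2f(0)$ is
$$a_1=\max\Big\{\frac{s-\gamma}{2s+\beta},\ \frac{s-1}{2s-2+2\gamma'+\beta}\Big\}.\tag{2.2}$$
The first term uses the curvature of the horn, and the second its thickness. The exponent for $f(x)$ at $x=(0,n^{-\tau})$ is
$$a_0=\min\Big\{\frac s{2s+\beta},\ s\tau,\ \tau+a_1\Big\}.\tag{2.3}$$
The univariate rule takes the rate $h^s$, with $h$ the smallest radius such that $nh^{2s}\mu(B(x,h))\ge1$. It gives only the first two terms of (2.3), so it is wrong on the nonempty interval $a_1/(s-1)<\tau<s/(2s+\beta)-a_1$. See Section 6.6 for the computations.

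## 3. The Modulus of Continuity

Below, $c$ and $C$ are positive constants that do not depend on $n,\varepsilon,t$ or $x$. We write $\|\cdot\|_\mu$ for the norm of $L^2(\mu)$, $\mathcal P$ for the polynomials of degree at most $m$, and $J_xf\in\mathcal P$ for the Taylor polynomial of $f$ at $x$.

**3.1. Reduction of the risk.** Put $\varepsilon=n^{-1/2}$ and
$$\omega(x)=\sup\{|\partial^\nu f(x)|:\ \|f\|\le1,\ \|f\|_\mu\le\varepsilon\}.$$
A fixed bump multiplied by $\varepsilon$ gives the first of the bounds
$$c\varepsilon\le\omega(x)\le1,\qquad|\omega(x)-\omega(x')|\le C|x-x'|^\alpha,\tag{3.1}$$
and the others follow from $\|f\|\le1$.

**Proposition 1.** *Let $\mu$ and $Q$ be arbitrary laws, with $Q$ supported in a fixed ball if $p=\infty$. For large $n$,*
$$c(\log n)^{-1}\|\omega\|_{L^p(Q)}\le\mathcal R_n\le C\log n\,\|\omega\|_{L^p(Q)}.$$

For a Dirac target, this is the reduction of Donoho and Liu (1991) and Donoho (1994). We include a proof of the integrated form that we need. It shows that Theorem 1 remains true when $\mu$ and $Q$ are multiplied by measurable densities bounded away from $0$ and $\infty$.

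**3.2. The estimator.** Let $\hat\mu$ be a law, with modulus $\hat\omega$. For all $f\in C^s$ we have $|\partial^\nu f(x)|\le\hat\omega(x)(\|f\|+\|f\|_{\hat\mu}/\varepsilon)$. The Hahn–Banach theorem in $C^s\oplus L^2(\hat\mu)$ gives a function $w_x$ with $\|w_x\|_{\hat\mu}\le\hat\omega(x)/\varepsilon$ and $|\partial^\nu f(x)-\int w_xf\,d\hat\mu|\le\hat\omega(x)$ on $\Sigma$. Set $w_x$ to zero where its absolute value exceeds $\hat\omega(x)/\varepsilon^2$. This changes the integral by at most $\hat\omega(x)$, so
$$\sup_{f\in\Sigma}\Big|\partial^\nu f(x)-\int w_xf\,d\hat\mu\Big|\le2\hat\omega(x),\qquad\|w_x\|_{\hat\mu}\le\frac{\hat\omega(x)}\varepsilon,\qquad|w_x|\le\frac{\hat\omega(x)}{\varepsilon^2}.\tag{3.2}$$

Let $h=n^{-1/\alpha}$, and split the data into $\lceil\log^2n\rceil$ blocks of equal size. For $x\in h\mathbb Z^d$, let $T_{\hat\mu}(x)$ be the median of the block means of $w_x(X_i)Y_i$, clipped to $[-1,1]$. Elsewhere, use the value at the nearest grid point. The median of means goes back to Nemirovsky and Yudin (1983).

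## 4. A Finite-Dimensional Substitute for the Modulus

The modulus is a supremum over a function space, so the theory of subanalytic sets does not apply to it directly. We remove the function space in two steps.

First, by Fefferman's finiteness principle, a smooth function can be prevented from being large at $x$ only by configurations of $k$ design points at which it is small. Second, we cover the set of these configurations by a few analytic charts. If in some chart all $k$ points sweep out enough design mass, the configurations cannot be avoided. Otherwise, all of them can be avoided at a small cost in $L^2(\mu)$.

**4.1. Atlases.** We write $\exists^\delta\lambda$ for "there is $\lambda_0\in[\delta,1]$ such that for all $\lambda\in[\lambda_0,2\lambda_0]$".

**Definition 2.** Let $(E_z)$ be a subanalytic family of subsets of $[0,1]^N$. An *atlas* consists of a constant $C_0$ and finitely many subanalytic families of $C^1$ maps $\psi_{i,z,\lambda}:(0,1)^N\to E_z$, called the *charts* of $E_z$. Each family is defined on a subanalytic set of pairs $(z,\lambda)$ with $\lambda\in(0,2]^N$. We require two properties.

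(a) For all $z$, $u\in E_z$ and $\delta\in(0,1)$: $\exists^\delta\lambda_N\cdots\exists^\delta\lambda_1$, the image of some $\psi_{i,z,\lambda}$ is within distance $C_0\delta^{1/C_0}$ of $u$.

(b) For each chart $\psi$ there is a cube of side $1/C_0$ in $(0,1)^N$ on which every minor $M$ of $d\psi$ satisfies $|M|\ge C_0^{-1}\sup|M|$.

Every interval $[\lambda_0,2\lambda_0]$ contains a power of $2$. Hence (a) implies, for small $\delta$ and all $z$, that
$$\text{at most }C\log^N(1/\delta)\text{ charts suffice for their images to be }\delta\text{-dense in }E_z.\tag{4.1}$$
We use the form (a) because it is a first-order statement, which matters for Theorem 3.

**Proposition 2.** *Every subanalytic family has an atlas. The charts can be taken of the form $H_i(\mathbf c,\cdot)$ with $\mathbf c\in K_i$, where $K_i$ is compact and $H_i$ is analytic near $K_i\times[0,1]^N$. A semialgebraic family has a semialgebraic atlas.*

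Coverings by polylogarithmically many analytic charts go back to Yomdin; see Binyamini and Novikov (2019) and Cluckers *et al.* (2019). We derive the version we need from the preparation theorem.

**4.2. The substitute.** Take $g=1$, so that $U$ has density $\pi(u)=\prod\beta_iu_i^{\beta_i-1}$, and let $\mu$ be the law of $G(t,U)$. Let $k=k(d,m)$ be the integer of Lemma 1 below, and put $N=kD$.

A parameter $z$ consists of:

- $t\in(0,1)^r$, a point $x\in\mathbb R^d$ and a number $b\in(0,1]$;
- tolerances $\eta_1,\dots,\eta_k\in(0,1]$;
- boxes $\Delta_1,\dots,\Delta_k\subset(0,1)^D$, each a product of half-open intervals;
- symmetric arrays $\ell_{ij},\kappa_{ij}\in(0,1]$, for $i\ne j$ in $\{0,\dots,k\}$.

For $u=(u_1,\dots,u_k)\in((0,1)^D)^k$, put $x_0=x$ and $x_j=G(t,u_j)$. Let $E_z$ be the set of $u$ such that:

(E1) $u_j\in\Delta_j$ whenever $\eta_j<1$;

(E2) $\min(1,|x_i-x_j|)\le\ell_{ij}$ for all $i\neq j$;

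(E3) $\partial^\nu P_0(x)\le b$ for all $P_0,\dots,P_k\in\mathcal P$ that satisfy
$$|\partial^lP_i(x_i)|\le1,\qquad|\partial^l(P_i-P_j)(x_i)|\le\kappa_{ij}|x_i-x_j|^{m-|l|},\qquad|P_j(x_j)|\le\eta_j\ \ (j\ge1)\tag{4.2}$$
for all $i\ne j$ and $|l|\le m$, with $0^0=1$.

The family $(E_z)$ is subanalytic. It depends on $G,\nu$ and $m$, but not on $\theta$. Fix an atlas for it.

For a chart $\psi=(\psi_1,\dots,\psi_k)$, let $V_j(\psi)$ be the supremum of the absolute values of all $D\times D$ minors of $d\psi_j$. Call a chart of $E_z$ *wide* if
$$\eta_j^2\,V_j(\psi)\,\inf_{\Delta_j}\pi\ge\varepsilon^2\qquad\text{for every }j\text{ with }\eta_j<1.\tag{4.3}$$
Call $z$ *admissible* if $\kappa_{ij}=\ell_{ij}^\alpha$ for all $i\ne j$. Define
$$\rho(t,x,\varepsilon)=\inf\{b:\ E_z\text{ has a wide chart for some admissible }z=(t,x,b,\dots)\}.$$
The choice $b=\eta_j=\ell_{ij}=1$ shows that $\rho\le1$. Every quantifier in the definition of $\rho$ ranges over a finite-dimensional space.

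**Proposition 3.** *Put $L=\log(1/\varepsilon)$. For all $t$ and $x$, and all small $\varepsilon$,*
$$L^{-C}\rho(t,x,\varepsilon)\le\omega(x)\le C\rho(t,x,\varepsilon).$$

## 5. Discussion

**5.1. About the logarithms.** Some logarithmic factor in (2.1) is unavoidable. For instance, a product of two uniform variables has density $\log(1/x)$, and such a factor enters the rate at $0$, as in the second example of Gaïffas (2005). We do not identify the exact slowly varying factor.

**5.2. Relation to volume asymptotics.** For $s\le1$, the modulus solves $\int(\omega-|x-y|^s)_+^2\,d\mu(y)=\varepsilon^2$ as long as it is less than $1$. Power laws are then to be expected from the integration theorem of Comte *et al.* (2000). Watanabe (2009) likewise obtains rational learning coefficients in parametric models from volumes and resolution of singularities. For $s>1$, no such integral formula is available, and Proposition 3 takes its place.

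**5.3. Gaussian latent variables.** Suppose that $U$ and $U'$ are standard Gaussian vectors. Transport them to cubes by a semialgebraic bijection in each coordinate. Their densities $\pi,\pi'$ are then bounded and definable in $\mathbb R_{\rm an,exp}$.

The proof of Proposition 3 uses only property (6.2) of $\pi$. This property holds for the images of a grid of mesh $1/L$ on $[-C\sqrt L,C\sqrt L]^D$. In the proof of Theorem 1, apply the operator $W$ to $\max(\bar\rho^{\,p}\pi',\varepsilon^p)$. The resulting function $\bar{\mathcal R}$ is definable in $\mathbb R_{\rm an,exp}$, so $\log\bar{\mathcal R}(\varepsilon)/\log\varepsilon$ has a limit. Thus $\mathcal R_n=n^{-a+o(1)}$ for some $a$. We do not claim rationality in this case.

**5.4. On Theorems 2 and 3.** Both are statements of principle. The estimator and the algorithm use exhaustive search, and we give no bound on their running time. The estimator uses the value of $s$.

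## 6. Proofs

### 6.1. Proof of the main results

*Proof of Theorem 1.* By Proposition 1 we may take $g=g'=1$. Put $\bar\rho=\max(\rho,\varepsilon)$ and $t=(\varepsilon^{2\tau_1},\dots,\varepsilon^{2\tau_r})$. By (3.1) and Proposition 3, $L^{-C}\bar\rho\le\omega\le C\bar\rho$.

*Step 1: removing the integral.* Let $p<\infty$. For $v$ in the latent cube $(0,1)^{D'}$ of the target, put
$$\Phi(v)=\bar\rho\big(t,\,G'(t,(v_i^{1/\beta'_i})_i),\,\varepsilon\big)^p\in[\varepsilon^p,1].$$
Then $\int\Phi=\int\bar\rho^{\,p}\,dQ$. Eliminate the last variable by setting
$$W\Phi=\sup_{\lambda>0}\lambda\,\mathrm{Leb}\{v_{D'}:\Phi(v)>\lambda\}.$$
This function also takes values in $[\varepsilon^p,1]$, and
$$W\Phi\le\int\Phi\,dv_{D'}\le\varepsilon^p+W\Phi\int_{\varepsilon^p}^1\frac{d\lambda}\lambda\le(1+pL)\,W\Phi.$$
Iterate, and put $\bar{\mathcal R}(\varepsilon)=(W^{D'}\Phi)^{1/p}$.

For $p=\infty$, let $\bar{\mathcal R}(\varepsilon)$ be the supremum of $\bar\rho$ on the support of $Q$. These supports form a subanalytic family in $t$, and $\|\omega\|_{L^\infty(Q)}$ is the supremum of $\omega$ on the support, by continuity. In both cases, Proposition 1 gives
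$$L^{-C}\bar{\mathcal R}(\varepsilon)\le\mathcal R_n\le L^C\bar{\mathcal R}(\varepsilon),\qquad\varepsilon\le\bar{\mathcal R}(\varepsilon)\le1.\tag{6.1}$$

*Step 2: the exponent.* Let $\mathbb K$ be the field generated over $\mathbb Q$ by the coordinates of $\theta$. Besides subanalytic data, the definition of $\rho$ uses only powers with exponents in $\mathbb K$. The operator $W$ preserves definability, because a definable subset of the line is a union of a uniformly bounded number of intervals. So $\bar{\mathcal R}$ is definable in $\mathbb R_{\rm an}^{\mathbb K}$. By (A4), $\bar{\mathcal R}(\varepsilon)\sim c\,\varepsilon^{2a}$ with $a\in\mathbb K$. Now (6.1) gives (2.1), with $0\le a\le1/2$.

*Step 3: dependence on $\theta$.* The atlas does not depend on $\theta$. Hence $\bar{\mathcal R}$ is definable in $\mathbb R_{\rm an,exp}$ jointly in $(\varepsilon,\theta)$, and so is
$$a(\theta)=\lim_{\varepsilon\to0}\frac{\log\bar{\mathcal R}(\varepsilon)}{2\log\varepsilon}.$$
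Partition the parameter set into finitely many analytic cells on which $a$ is analytic. By Step 2, each cell is covered by the countably many sets $\{B\ne0,\ aB=A\}$, where $A$ and $B$ are integer polynomials in $\theta$.

By Baire's theorem, one of these sets has interior in the cell. For this pair, $aB=A$ on the whole cell by analyticity, and $\{B=0\}$ has smaller dimension in the cell. Induction on the dimension gives a finite list. The set on which a given formula holds is definable, so it meets any segment in finitely many intervals. ∎

*Proof of Theorem 3.* The family $(E_z)$ is semialgebraic and can be written down from the input. Being an atlas is a first-order property. By Proposition 2 and (A5), there is an atlas with real algebraic coefficients and an integer $C_0$. Enumerate all candidates and test each one by (A5), until an atlas is found.

Proposition 3 holds for any atlas, and all powers that occur are rational. We therefore obtain a semialgebraic formula for a function $\bar{\mathcal R}$ that satisfies (6.1). Finally, enumerate the rationals $a$ and test the sentence "there is $C$ such that $C^{-1}\le\varepsilon^{-2a}\bar{\mathcal R}(\varepsilon)\le C$ for all small $\varepsilon$". It is true exactly for $a=a(\theta)$. ∎

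Theorem 2 is proved in Section 6.4.

### 6.2. Proof of Proposition 3

**Lemma 1.** *There are $k=k(d,m)$ and $C$ with the following property. Let $S\subset\mathbb R^d$, $\varphi:S\to[0,\infty)$, $x\in\mathbb R^d$ and $b>0$. Suppose that every $S'\subset S$ with at most $k$ points admits $F\in\Sigma$ with $\partial^\nu F(x)=b$ and $|F|\le\varphi$ on $S'$. Then there is $F$ with $\|F\|\le C$, $\partial^\nu F(x)=b$ and $|F|\le C\varphi$ on $S$.*

*Proof.* If $m=0$, take $k=1$ and $F(y)=(b-|y-x|^\alpha)_+$.

Otherwise take $k=k_0(1+\dim\mathcal P)$, with $k_0$ as in (A7). For $\#S'\le k_0$, let $\Gamma(S')$ be the set of jets $J_xF$ of the functions $F$ in the hypothesis. It is convex, and it is compact by the Arzelà–Ascoli theorem. Any $1+\dim\mathcal P$ of these sets intersect. By Helly's theorem, they all contain a common polynomial $P$. Apply (A7) to $P$. ∎

**Lemma 2.** *Let $\psi$ be a chart and $V_j=V_j(\psi)$.*

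*(i) For $\delta\le1$, the $\delta$-neighbourhood of the image of $\psi_j$ has volume at most $C(V_j+\delta)$.*

*(ii) If $V_j>0$ and $y$ is uniform on the cube of Definition 2(b), then $\psi_j(y)$ has a density bounded by $C/V_j$.*

*Proof.* (i) By definable choice, there is a subanalytic family of sets $S\subset(0,1)^N$, one for each chart, that $\psi_j$ maps bijectively onto its image. Then $\dim S\le D$, so $\mathcal H^D(S)\le C$ by (A2). The Jacobian of $\psi_j$ along any $D$-plane is at most $CV_j$. By the area formula, the image has volume at most $CV_j$. The second part of (A2) completes the proof.

(ii) On the cube, one fixed $D\times D$ minor of $d\psi_j$ is at least $V_j/C_0$ in absolute value. Fix the other $N-D$ variables. The resulting map is a local diffeomorphism. Its fibres are discrete and belong to a subanalytic family, so they have at most $C$ points. Apply the area formula, and integrate over the fixed variables. ∎

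*Proof of Proposition 3: upper bound.* Let $z=(t,x,b,\dots)$ be admissible and let $\psi$ be a wide chart of $E_z$. Suppose that $\|f\|\le c_1$ and $\|f\|_\mu\le c_1\varepsilon$, with $c_1$ small. Draw $y$ as in Lemma 2(ii), and put $u=\psi(y)\in E_z$.

If $\eta_j<1$, then $u_j\in\Delta_j$. By (4.3), the density of $u_j$ is at most $C\eta_j^2\varepsilon^{-2}\pi$. Hence $\mathbb Ef(x_j)^2\le Cc_1^2\eta_j^2$ and
$$\mathbb P(|f(x_j)|>\eta_j)\le Cc_1^2<1/k.$$
If $\eta_j=1$, then $|f(x_j)|\le\eta_j$ automatically. So some $u\in E_z$ has $|f(x_j)|\le\eta_j$ for all $j$.

For this $u$, put $P_i=J_{x_i}f$. Taylor's formula gives
$$|\partial^l(P_i-P_j)(x_i)|\le Cc_1\min(1,|x_i-x_j|)^\alpha\,|x_i-x_j|^{m-|l|}.$$
By (E2) and admissibility, (4.2) holds. Then (E3) gives $\partial^\nu f(x)\le b$. Thus $c_1\omega(x)\le\rho$.

*Lower bound.* Fix $0<b<\rho(t,x,\varepsilon)$. We construct a function that is small on the design and whose derivative at $x$ is of order $b$.

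*Step 1: discretization.* Products of the intervals $[2^{-i-1},2^{-i})$, $0\le i\le CL$, give a family $\mathcal D$ of at most $L^C$ boxes such that
$$\mathbb P\Big(U\notin\bigcup_{\Delta\in\mathcal D}\Delta\Big)\le\varepsilon^2,\qquad\sup_\Delta\pi\le C\inf_\Delta\pi\le\varepsilon^{-C}\quad(\Delta\in\mathcal D).\tag{6.2}$$
Choose $\delta=\varepsilon^{C}$ so small that $\delta\sup_\Delta\pi\le\varepsilon^2$ for all $\Delta\in\mathcal D$. Put $\zeta=\varepsilon^{1/\alpha}$.

Let $\mathcal Z$ be the set of admissible $z$ with the given $(t,x,b)$ for which $\Delta_j\in\mathcal D$, the $\eta_j$ are powers of $2$ in $[\varepsilon,1]$, and the $\ell_{ij}$ are powers of $2$ in $[\zeta,1]$. For each $z\in\mathcal Z$, use (4.1) to select charts whose images are $\delta$-dense in $E_z$. In total, at most $L^C$ pairs $(z,\psi)$ are selected.

*Step 2: an envelope.* Since $b<\rho$, no selected chart is wide. For each pair $(z,\psi)$, choose $j$ with $\eta_j<1$ at which (4.3) fails. Mark the set
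$$B=\{v\in\Delta_j:\ \operatorname{dist}(v,\operatorname{image}\psi_j)\le\delta\}$$
with the height $2\eta_j\le1$. By Lemma 2(i) and (6.2),
$$(2\eta_j)^2\,\mathbb P(U\in B)\le C\eta_j^2(V_j+\delta)\inf_{\Delta_j}\pi\le C\varepsilon^2.$$

Put $\varphi(v)=1$ outside the boxes of $\mathcal D$. Inside them, let $\varphi(v)$ be the maximum of the power of $2$ in $[\varepsilon,2\varepsilon)$ and the heights of the marked sets containing $v$. The values of $\varphi$ are powers of $2$ in $[\varepsilon,1]$, and
$$\mathbb E\varphi(U)^2\le L^C\varepsilon^2.\tag{6.3}$$

*Step 3: no configuration obstructs the envelope.* Let $u=(u_1,\dots,u_k)$ be arbitrary. Define $z\in\mathcal Z$ as follows. Put $\eta_j=\varphi(u_j)$. Choose $\Delta_j\ni u_j$ if $\eta_j<1$, and any $\Delta_j\in\mathcal D$ otherwise. Let $\ell_{ij}$ be the smallest power of $2$ that is at least $\max(\zeta,\min(1,|x_i-x_j|))$.

Suppose that $u\in E_z$. Then $u$ is within $\delta$ of the image of a selected chart of $E_z$. For the index $j$ chosen for this chart, $u_j$ lies in the marked set. This gives $\varphi(u_j)\ge2\eta_j=2\varphi(u_j)$, a contradiction.

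So $u\notin E_z$. Conditions (E1) and (E2) hold, hence (E3) fails. After scaling down, we obtain $P_0,\dots,P_k$ satisfying (4.2) and $\partial^\nu P_0(x)=b$.

Take a maximal set $I\ni0$ of indices whose points $x_i$ are $\zeta$-separated. For distinct $i,j\in I$ we have $\kappa_{ij}\le2|x_i-x_j|^\alpha$. By (A6), there is $F$ with $\|F\|\le C$ and $J_{x_i}F=P_i$ for $i\in I$. If $j\notin I$, some $i\in I$ has $|x_i-x_j|<\zeta$, and then
$$|F(x_j)|\le|(F-P_i)(x_j)|+|(P_i-P_j)(x_j)|+|P_j(x_j)|\le C\zeta^\alpha+\eta_j\le C\eta_j.$$
Thus $\partial^\nu F(x)=b$ and $|F(G(t,u_j))|\le C\varphi(u_j)$ for all $j$.

*Step 4: extension.* Let $S$ be the image of $G(t,\cdot)$, and give $y\in S$ the tolerance $\min\{\varphi(v):G(t,v)=y\}$. By Step 3, Lemma 1 applies with $b/C$ in place of $b$. It yields $F$ with $\|F\|\le C$, $\partial^\nu F(x)=b/C$ and $|F(G(t,\cdot))|\le C\varphi$. By (6.3), $\|F\|_\mu\le L^C\varepsilon$. Hence $\omega(x)\ge L^{-C}b$. Let $b$ increase to $\rho$. ∎

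### 6.3. Proof of Proposition 2

*Construction and property (a).* We prove a more general statement by induction on $N$. Let $F(z,u)$ be a bounded subanalytic map, defined for $u\in E_z$. Then there are charts
$$H_i(\mathbf c_i(z,\lambda),\cdot):(0,1)^N\to F(z,E_z),$$
with $\mathbf c_i$ subanalytic and $H_i$ as in the proposition, that satisfy (a) with $F(z,u)$ in place of $u$. We always take $K_i$ to be the closure of the range of $\mathbf c_i$. The proposition is the case $F(z,u)=u$.

For $N=0$, use the constant chart $F(z)$. For $N\ge1$, write $w=(z,u_1,\dots,u_{N-1})$ and apply (A3) in the variable $u_N$. We may treat each piece separately. On a graph, $F$ is a function of $w$, and the induction hypothesis applies directly.

On a band, $u_N=\zeta(w)\pm v$ with $v_-(w)<v<v_+(w)$. A bounded term $A(w)v^e$ equals $(Av_+^e)(v/v_+)^e$ if $e\ge0$. If $e<0$, it equals $(Av_-^e)(v_-/v)^{-e}$, or it vanishes where $v_-=0$. The new coefficients are bounded. Therefore
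$$F=\Psi\big(\mathbf c(w),\,(v/v_+)^{1/q},\,(v_-/v)^{1/q}\big),\tag{6.4}$$
where $\mathbf c$ is bounded and $\Psi$ is analytic near the closure of the range of its argument. In particular, $\Psi$ is Lipschitz on that compact set.

For $\lambda\in(0,2]$, consider two kinds of windows:
$$(v_-,v_+)\cap(\lambda v_+/4,\ \lambda v_+)\qquad\text{and}\qquad(v_-,v_+)\cap(v_-/\lambda,\ 4v_-/\lambda).$$
Write a nonempty window as $(v_0,v_1)$. Parametrize it by $v=v_1(1-\gamma y_N)$, where $y_N\in(0,1)$ and $\gamma=1-v_0/v_1\le3/4$. Then (6.4) becomes
$$F=\tilde\Psi(\tilde{\mathbf c}(w,\lambda),y_N),\qquad\tilde{\mathbf c}=\big(\mathbf c,\ (v_1/v_+)^{1/q},\ (v_-/v_1)^{1/q},\ \gamma\big).$$
The map $\tilde{\mathbf c}$ is bounded and subanalytic. If $\tilde K$ is the closure of its range, then $\tilde\Psi$ is analytic near $\tilde K\times[0,1]$.

For each kind of window, apply the induction hypothesis to $\tilde{\mathbf c}$, on the set where the window is nonempty, with parameter $(z,\lambda_N)$ and $\lambda_N=\lambda$. Composing the resulting charts with $\tilde\Psi$ gives charts of the required form.

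To check (a), take a point of the band.

- If $v/v_+\ge\delta$, put $\lambda_0=v/v_+$. Then $v$ lies in the closure of the first window for every $\lambda\in[\lambda_0,2\lambda_0]$.
- If $v_-/v\ge\delta$, the same is true of the second window, with $\lambda_0=v_-/v$.
- Otherwise replace $v$ by $\delta v_+$. By (6.4), this changes $F$ by at most $C\delta^{1/q}$, and we are in the first case.

The induction hypothesis and the Lipschitz property of $\tilde\Psi$ now give (a).

*Property (b).* Every minor $M(\mathbf c,y)$ is analytic near $K_i\times[0,1]^N$. Let $e(\mathbf c)$ be the supremum of the numbers $e$ for which there is a cube of side $e$ on which all minors satisfy $|M(\mathbf c,\cdot)|\ge e\sup|M(\mathbf c,\cdot)|$. This function is subanalytic. It is positive, because a nonzero analytic function has a nowhere dense zero set.

Suppose that its infimum on $K_i$ is $0$. Curve selection gives an arc $\mathbf c(\vartheta)$ in $K_i$, analytic at $\vartheta=0$, with $e(\mathbf c(\vartheta))\to0$ as $\vartheta\downarrow0$. Along the arc, each minor either vanishes identically or has the form $\vartheta^j(M_0(y)+O(\vartheta))$, uniformly in $y$, with $M_0$ analytic and nonzero. A closed cube that avoids the zeros of all the $M_0$ shows that $e(\mathbf c(\vartheta))$ stays bounded below. This contradiction proves (b).

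If the family is semialgebraic, the last sentence of (A3) makes every step of the construction semialgebraic. ∎

### 6.4. Proof of the upper bounds

*Proof of Proposition 1: upper bound.* Use $T_\mu$. At a grid point $x$, each block mean has bias at most $2\omega(x)$ and variance at most $C\omega(x)^2\log^2n$, by (3.2). Chebyshev's and Hoeffding's inequalities give
$$\mathbb P\big(|T_\mu(x)-\partial^\nu f(x)|>C\omega(x)\log n\big)\le e^{-c\log^2n}.\tag{6.5}$$
By (3.1) and the choice of $h$, this extends to every $x$. The error never exceeds $2$, and $\omega\ge c\varepsilon$. For $p<\infty$, take $p$-th moments and integrate with respect to $Q$. For $p=\infty$, use a union bound over the polynomially many grid points near the support of $Q$. ∎

For Theorem 2 we estimate the design by the minimum complexity method of Barron and Cover (1991). Put $\tilde X_i=X_i+hZ_i$, where the $Z_i$ are independent and uniform on $[-1,1]^d$. Let $\tilde\mu$ be the law of $\tilde X_i$.

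A *description* $e$ consists of integers $D,M\ge1$, a rational $\beta\in(0,\infty)^D$, a rational $\delta>0$, and finitely many polynomial maps $[0,1]^{D+d+1}\to\mathbb R^D\times\mathbb R^{d+1}$ with rational coefficients. Let $\Gamma$ be the union of their images. For $u\in(0,1)^D$, take the lexicographically first point $(u',v)\in\Gamma$ with $|u'-u|\le\delta$, and put $v=0$ if there is none. Set $(G_e(u),g_e(u))=v$, and clip $g_e$ to $[1/M,M]$.

Let $q_e$ be the density of $G_e(U)+hZ$, where $U$ has density proportional to $g_e(u)\prod u_i^{\beta_i-1}$. Let $|e|$ be the length of $e$ in a standard prefix-free binary code, so that $\sum_e2^{-|e|}\le1$.

**Lemma 3.** *For every tame design and every $A>0$, and for large $n$, there is a description $e^*$ with $|e^*|\le(\log n)^C$ such that $q_{e^*}$ is within $Cn^{-A}$ of $\tilde\mu$ in total variation.*

*Proof.* Put $F=(G(t_n,\cdot),g)$. By cell decomposition, $F$ is $C^1$ outside a closed set $S$ of dimension less than $D$. We may assume that $S$ contains the boundary of the cube and belongs to a fixed subanalytic family. The density of $U$ lies in $L^{1+c}$. By (A2), the set $\Omega=\{u:\operatorname{dist}(u,S)\ge n^{-A_1}\}$ therefore has probability at least $1-n^{-A}$ if $A_1$ is large.

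The supremum of $|F|+|dF|$ on $\{\operatorname{dist}(\cdot,S)\ge n^{-A_1}/2\}$ is finite. As a function of $n$, it is definable in $\mathbb R_{\rm an}^{\mathbb R}$. By (A4), it is at most $R=n^{A_2}$ for some integer $A_2\geq0$ and large $n$.

Apply Proposition 2 to the sets $\{(u,F(u)/R):|F(u)|\le R\}$, with $(t_n,R)$ as parameter and with the ambient cube rescaled. Let $\delta=n^{-A_3}$, with $A_3$ an integer. By (4.1), $(\log n)^C$ charts are $\delta/2$-dense.

These charts extend holomorphically, with a common bound, to a fixed complex neighbourhood of the cube. So each is within $\delta/2$ of a polynomial map of degree $O(\log n)$ whose coefficients are rationals of $O(\log n)$ bits. Multiply the last $d+1$ components by $R$, and put the resulting maps in $e^*$. Round $\beta$ to within $n^{-A}$, and take $M$ with $1/M\le g\le M$.

For $u\in\Omega$, the point $(u',v)$ exists. Moreover, $|v-F(u'')|\le\delta R$ for some $u''$ with $|u''-u|\le2\delta$. If $A_3$ is large, it follows that
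$$|v-F(u)|\le3\delta R\le hn^{-A}.$$
The two latent laws thus differ by $O(n^{-A})$ in total variation. Finally, the laws of $x+hZ$ and $x'+hZ$ differ by at most $C|x-x'|/h$. ∎

*Proof of Theorem 2.* Let $\hat e$ maximize $4^{-|e|}\prod_{i\le n/2}q_e(\tilde X_i)$, and let $\hat\mu$ have density $q_{\hat e}$. The estimator is $T_{\hat\mu}$, computed from the pairs $(\tilde X_i,Y_i)$ with $i>n/2$. Averaging over the $Z_i$ removes the randomization without increasing the risk.

Write $H^2(q,q')=1-\int\sqrt{qq'}$. Take $e^*$ from Lemma 3, with $A=p+2$, or $A=3$ if $p=\infty$. If the $\tilde X_i$ had density $q_{e^*}$, Markov's inequality for the square root of the likelihood ratio would give
$$\mathbb P(\hat e=e)\le2^{|e^*|-|e|}\big(1-H^2(q_e,q_{e^*})\big)^{\lfloor n/2\rfloor}.$$
Sum over $e$, and return to the true law at a cost of $Cn^{1-A}$. With probability at least $1-Cn^{1-A}$, we get $H(\hat\mu,\tilde\mu)\le\Lambda\varepsilon$, where $\Lambda=(\log n)^C$. The complementary event contributes a negligible amount to the risk.

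On the good event, every bounded function $F$ satisfies
$$\big|\|F\|_{\hat\mu}-\|F\|_{\tilde\mu}\big|\le2\Lambda\varepsilon\sup|F|,\qquad\Big|\int F\,d(\hat\mu-\tilde\mu)\Big|\le2\Lambda\varepsilon\big(\|F\|_{\hat\mu}+\|F\|_{\tilde\mu}\big).$$
For $f\in\Sigma$ we also have $|f(\tilde X_i)-f(X_i)|\le C/n$.

The first inequality gives $\|f\|_\mu\le\|f\|_{\hat\mu}+C\Lambda\varepsilon$, and hence $\hat\omega\le C\Lambda\omega$. Together with (3.2), it also gives $\|w_x\|_{\tilde\mu}\le C\Lambda\hat\omega(x)/\varepsilon$. By the second inequality and (3.2), $w_x(\tilde X_i)Y_i$ has conditional bias at most $C\Lambda^2\hat\omega(x)$. Its conditional variance is at most $Cn\Lambda^2\hat\omega(x)^2$.

So (6.5) holds conditionally, with an extra factor $\Lambda^3$. As before, the risk is at most $(\log n)^C\|\omega\|_{L^p(Q)}$. Proposition 1 and Theorem 1 finish the proof. ∎

### 6.5. Proof of the lower bound in Proposition 1

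Put $\|f\|_*=\max(\|f\|,\|f\|_\mu/\varepsilon)$. If $\|f-f'\|_*\le2$, the Kullback–Leibler divergence between the two laws of the sample is at most $2/\sigma^2$. For $p=\infty$, the two-point method applied to $\pm f$ gives the result. Assume from now on that $p<\infty$.

*Step 1: localization.* Equip $\mathcal P$ with the quotient of $\|\cdot\|_*$ under $J_x$, and lift an Auerbach basis. This gives a linear operator $\Pi_x$ of rank $\dim\mathcal P$ with
$$J_x\Pi_xf=J_xf,\qquad\|\Pi_xf\|_*\le C\|f\|_*.$$
For a half-open dyadic cube $I$ of side $2^{-j}\le1$, let $\Pi_I$ be this operator at the centre of $I$. Put $\Theta_I=\Pi_I$ if $j=0$. Otherwise put $\Theta_I=\Pi_I-\Pi_{I'}$, where $I'$ is the parent of $I$.

By Taylor's formula,
$$|\partial^l(f-\Pi_If)|\le C2^{-j(s-|l|)}\|f\|_*\quad\text{on }3I,\qquad|l|\le m.\tag{6.6}$$
The same bound therefore holds for $\Theta_If$. Let $0\le\chi_I\le1$ be a standard cutoff, equal to $1$ near $I$ and supported in $2I$. Leibniz's rule gives $\|\chi_I\Theta_If\|_*\le C\|f\|_*$.

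The operator $\chi_I\Theta_I$ has rank at most $2\dim\mathcal P$. Let $(f_{I,i})_i$ be an Auerbach basis of its range for $\|\cdot\|_*$, padded with zeros. Let $I_j(x)$ be the cube of side $2^{-j}$ that contains $x$. Telescoping and (6.6) give
$$\omega(x)\le C\sum_{j\le J}\sum_i|\partial^\nu f_{I_j(x),i}(x)|+C2^{-J\alpha}.$$
By (3.1), the last term is at most $\omega(x)/2$ for some $J=O(\log n)$.

*Step 2: Assouad's method.* Divide the cubes of each generation into $3^d$ classes, according to their position modulo $3$. By Step 1, there are an index $i$ and a finite family $\mathcal I$, contained in one class of one generation, such that
$$\sum_{I\in\mathcal I}\int_I|\partial^\nu f_{I,i}|^p\,dQ\ge c(\log n)^{-p}\|\omega\|^p_{L^p(Q)}.$$
The supports of these functions are disjoint, so all the sums $c\sum_{I\in\mathcal I}\pm f_{I,i}$ lie in $\Sigma$. Changing one sign costs a bounded Kullback–Leibler divergence. The two-point bound on each cube, averaged over the signs, shows that $\mathcal R_n^p$ is at least a constant times the left-hand side. ∎

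### 6.6. Computations of the example

By Proposition 1, it is enough to find the order of $\omega$. Put $x(u,v)=(u,u^\gamma+u^{\gamma'}v)$ and $h_n=n^{-1/(2s+\beta)}$.

*Upper bounds.* Let $\|f\|_*\le1$. Let $u$ be uniform on $[h,2h]$ with $h\le1/6$, and let $v$ be uniform on $(0,1/2)$. Each value of $f$ on the left-hand sides below has mean absolute value $O(\varepsilon h^{-\beta/2})$. Taylor's formula gives
$$\begin{aligned}
f(x(u,v))-2f(x(2u,v))+f(x(3u,v))&=B\,\partial_2f(0)+O(h^s),\\
f(x(u,v+\tfrac12))-f(x(u,v))&=\tfrac12u^{\gamma'}\big(\partial_2f(0)+O(h^{s-1})\big),\\
2f(x(u,v))-f(x(2u,v))&=f(0)+O(h^\gamma|\partial_2f(0)|+h^s),
\end{aligned}$$
where $B\ge ch^\gamma$ by strict convexity.

The first line with $h=h_n$ gives $|\partial_2f(0)|\le Ch_n^{s-\gamma}$. The second with $h=n^{-1/(2s-2+2\gamma'+\beta)}$ gives $|\partial_2f(0)|\le Ch^{s-1}$. So $|\partial_2f(0)|\le CA$, where $A=n^{-a_1}$. The third line with $h=h_n$ gives $|f(0)|\le Ch_n^s$. Consequently,
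$$|f(0,t)|\le C(h_n^s+tA+t^s).$$

*Lower bounds.* Let $\chi$ be a smooth cutoff equal to $1$ on the unit ball and supported in the ball of radius $2$. Put $H=A^{1/(s-1)}$.

If $s>\gamma$, put $h=A^{1/(s-\gamma)}$ and $\phi(u)=|u|^\gamma(1-\chi(u/h,0))$. Otherwise put $h=0$ and $\phi(u)=|u|^\gamma$. In both cases, $A\phi'$ has bounded $(s-1)$-Hölder seminorm near $0$. Hence
$$f(x)=A\,(x_2-\phi(x_1))\,\chi(x/H)$$
satisfies $\|f\|\le C$. Moreover,
$$\|f\|_\mu^2\le CA^2(h^{2\gamma+\beta}+H^{2\gamma'+\beta})\le C/n.$$
Since $\partial_2f(0)=A$, this proves (2.2).

For $t\le H$ we have $f(0,t)=tA$, while $tA\le t^s$ for $t>H$. A bump of radius $t/4$ at $(0,t)$ misses the design, so $\omega(0,t)\ge ct^s$. A bump of radius $2h_n$ at the origin gives $\omega(0,t)\ge ch_n^s$ for $t\le h_n$. Thus $\omega(0,t)\asymp h_n^s+tA+t^s$, which proves (2.3).

## Appendix A. Some Facts on Subanalytic Sets and Whitney Extension

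**A.1. Subanalytic sets.**

**(A1)** The subanalytic sets are the sets definable in the o-minimal structure $\mathbb R_{\rm an}$. In particular, a first-order formula built from subanalytic sets defines a subanalytic set. We use $C^1$ cell decomposition, definable choice, the uniform bound on the number of connected components in a family, and curve selection by analytic arcs. See Bierstone and Milman (1988) and van den Dries and Miller (1996).

**(A2)** Let $(S_z)$ be a subanalytic family of subsets of a fixed cube. If $\dim S_z\le j$, then $\mathcal H^j(S_z)\le C$. For $\delta\le1$, the $\delta$-neighbourhood of any $S_z$ has volume at most $\mathrm{Leb}(S_z)+C\delta$. See Yomdin and Comte (2004, Chapter 5); the second statement is the bound on tubes applied to the boundary of $S_z$.

**(A3)** *Preparation* (Parusiński (1994), Lion and Rolin (1997)). Take finitely many subanalytic functions of $(w,y)$ on a subanalytic subset of $\mathbb R^M\times[0,1]$. The domain has a finite subanalytic partition into graphs over $w$ and bands
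$$\{y=\zeta(w)\pm v:\ v_-(w)<v<v_+(w)\},\qquad0\le v_-<v_+,$$
with a fixed sign on each band. On a band, each of the functions has the form
$$A(w)\,v^e\,\mathcal U\big(\mathbf c(w),\ c_+(w)v^{1/q},\ c_-(w)v^{-1/q}\big).$$
Here $q\ge1$ and $qe$ are integers, and all functions of $w$ are subanalytic. The argument of $\mathcal U$ is bounded, and $\mathcal U$ is analytic and nonvanishing near the closure of its range. For semialgebraic data, all these objects can be taken semialgebraic (D. J. Miller (2006), applied to the algebraic power series).

**(A4)** For a subfield $\mathbb K\subset\mathbb R$, let $\mathbb R^{\mathbb K}_{\rm an}$ be $\mathbb R_{\rm an}$ with the powers $x^e$, $e\in\mathbb K$, adjoined. It is o-minimal, and every positive definable function on $(0,c)$ is asymptotic at $0$ to $Cx^e$ with $e\in\mathbb K$ (C. Miller (1994)). The structure $\mathbb R_{\rm an,exp}$, in which the exponential is adjoined, is o-minimal and has analytic cell decomposition (van den Dries and Miller (1994)).

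**(A5)** The first-order theory of the real field has effective quantifier elimination. A sentence is true over $\mathbb R$ if and only if it is true over the real algebraic numbers (Tarski (1951)).

**A.2. Whitney extension.**

**(A6)** Let $S\subset\mathbb R^d$ be finite. Suppose that polynomials $P_x\in\mathcal P$ satisfy $|\partial^lP_x(x)|\le1$ and $|\partial^l(P_x-P_y)(x)|\le|x-y|^{s-|l|}$ for $x,y\in S$ and $|l|\le m$. Then some $F$ with $\|F\|\le C(d,s)$ has $J_xF=P_x$ for all $x\in S$ (Stein (1970, Chapter VI)).

**(A7)** *Finiteness principle* (Fefferman (2005)). For $m\ge1$ there are $k_0$ and $C$, depending only on $d$ and $m$, with the following property. Let $S\subset\mathbb R^d$, $\varphi:S\to[0,\infty)$, $x\in\mathbb R^d$ and $P\in\mathcal P$. Suppose that every $S'\subset S$ with at most $k_0$ points admits $F\in\Sigma$ with $J_xF=P$ and $|F|\le\varphi$ on $S'$. Then some $F$ with $\|F\|\le C$ has $J_xF=P$ and $|F|\le C\varphi$ on $S$.

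This is Fefferman's main theorem for the Whitney convex sets $\{0\}$ at $x$ and $\{P'\in\mathcal P:|P'(y)|\le\varphi(y)\}$ at $y\in S\setminus\{x\}$.
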